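\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=30truemm,bottom=30truemm,left=25truemm,right=25truemm]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\FL}{FL}
\DeclareMathOperator{\acc}{acc}
\DeclareMathOperator{\MTM}{MTM}
\DeclareMathOperator{\MS}{SS}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\OO}{\mathcal{O}}
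\newcommand{\DD}{\mathcal{D}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\Eone}{\mathsf{E}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\ba}{{\bf a}}
\newcommand{\ca}{\mathring{\bf a}}
\newcommand{\Hft}{H^1_{\rm ft}}

\title{Rigidity and Riemann's problem for GKZ hypergeometric functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Fourier--Laplace transform preserves the number of accessory parameters of a simple holonomic $\DD$-module in any number of variables, whatever its singularities. In one variable this is the theorem of Katz and Bloch--Esnault on the index of rigidity. It follows that every composition factor of every GKZ system, confluent or not, is cohomologically rigid. We then solve Riemann's problem globally for the non-confluent systems whose Laurent polynomial contains all monomials of degree at most five. An irreducible local system of rank at least two on the complement of the principal $A$-determinant is then hypergeometric, up to a twist of rank one, as soon as its monodromy around the $A$-discriminant is a pseudo-reflection.
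\end{abstract}

\section{Introduction}

The Gauss hypergeometric function
\begin{equation}\label{Gauss}
{}_2F_1(\alpha,\beta,\gamma;z)=\frac{\Gamma(\gamma)}{\Gamma(\alpha)\Gamma(\gamma-\alpha)}\int_0^1t^{\alpha-1}(1-t)^{\gamma-\alpha-1}(1-zt)^{-\beta}dt
\end{equation}
can be described without any formula. Riemann showed that its local exponents at $0,1,\infty$ determine its differential equation, so that the equation has no accessory parameter. Levelt went further: every irreducible local system on $\PP^1\setminus\{0,1,\infty\}$ whose monodromy at $1$ is a pseudo-reflection is hypergeometric (see \cite{BH}). Katz \cite{Ka} explained how the absence of accessory parameters is related to the integral (\ref{Gauss}). Their number is unchanged by the Euler and Laplace transforms, and the integrand, being of rank one, has none. In this paper we extend these results to several variables.

Let $A=(\ba(1)\mid\cdots\mid\ba(N))=(a_{ij})$ be an integer $n\times N$ matrix and let $c\in\C^n$. The GKZ system $M_A(c)$ is the $\DD$-module on $\A^N$ defined by the operators
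\begin{equation}\label{GKZ}
\sum_{j=1}^Na_{ij}z_j\partial_j+c_i\quad(1\le i\le n),\qquad
\partial^u-\partial^v\quad(u,v\in\Z_{\ge0}^N,\ Au=Av).
\end{equation}
Its series and integral representations are well understood. In particular, Matsubara-Heo \cite{MH} constructed bases of cycles for the Laplace integral
\begin{equation}\label{Laplace}
\int_\Gamma\exp\Big\{\sum_{j=1}^Nz_jx^{\ba(j)}\Big\}x^{c-1}dx
\end{equation}
and for its Euler and residue variants, and expressed them by $\Gamma$-series. Much less is known about the description by local monodromy.

For Riemann's problem, the classical results are those of Picard and Terada \cite{Te} on Appell's $F_1$ and Lauricella's $F_D$. The rigidity of Appell's systems was studied by Haraoka--Ueno \cite{HU} and Haraoka--Kikukawa \cite{HK}, using presentations of the fundamental groups. No result of this kind seems to be available for a general matrix $A$. Loeser and Sabbah \cite{LS} characterise hypergeometric modules by their Euler characteristic, but this involves the singularities in every codimension.

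For Katz's theory, the invariance of the index of rigidity on $\PP^1$ was extended to irregular connections by Bloch--Esnault \cite{BE}; see also \cite{Ar}. Haraoka \cite{Ha} introduced middle convolution in several variables, and Matsubara-Heo and Oshima \cite{MO} applied it to a family of multivariate series. The one-variable proofs compute an Euler characteristic from local data. In higher dimension the number of accessory parameters is a first Betti number which the Euler characteristic does not determine, so these proofs do not carry over.

We have two aims: (I) to prove the invariance of the number of accessory parameters in all dimensions, and (II) to prove an analogue of Levelt's theorem for GKZ systems.

We treat (I) in \S\ref{SecWeight}--\S\ref{SecGKZ}. For an irreducible connection $L$ on an open subset of $\PP^N$, let $\acc(L)$ be the dimension of the space of first order deformations of $L$ which do not change the formal type at the singular points on a general line. The definition extends to any simple holonomic module $M$, and we prove
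\begin{equation}
\acc(\FL M)=\acc(M)
\end{equation}
for every total or partial Fourier--Laplace transform (Theorem \ref{thm:Fourier}). The same holds for middle convolution and, in the regular case, for the Radon transform. The idea is that a deformation preserves the formal types exactly when it underlies a mixed twistor $\DD$-module with two consecutive weights. This property is preserved both by minimal extension and by $\FL$. Since the integrand of (\ref{Laplace}) has rank one, it follows that every composition factor of $M_A(c)$ is rigid, for every $A$ and every $c$ (Theorem \ref{thm:GKZrigid}).

We treat (II) in \S\ref{SecDisc} and \S\ref{SecLevelt}, for non-confluent $A$ whose Laurent polynomial contains all monomials of degree at most $5$. We classify the irreducible local systems on the complement of the principal $A$-determinant whose monodromy around the $A$-discriminant is a pseudo-reflection. Apart from those of rank one, they are twists of hypergeometric ones (Theorem \ref{thm:Levelt}). Neither the rank nor the other local monodromies are prescribed, and the number $5$ cannot be lowered. The proof is microlocal and uses no presentation of the fundamental group. It applies equally to the discriminant of any sufficiently ample linear system on a smooth projective variety (Theorem \ref{thm:projective}). The closest earlier result in this direction is Formanek's characterisation of the Burau representation \cite{Fo}. For the remaining matrices $A$, including the confluent ones, we prove rigidity but no global classification.

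\vspace{1em}
\noindent\underline{General Notation}

Varieties are quasi-projective over $\C$, and those which carry $\DD$-modules are smooth. A \emph{connection} is an algebraic vector bundle with an integrable connection, possibly irregular. The functors $f_*,f_!,f^*,f^!$ on holonomic complexes are normalised as for perverse sheaves. Thus the ordinary pull-back of a connection $E$ by $f:Y\to X$ is $f^\circ E=f^*E[\dim Y-\dim X]$. We write $H^1(X,E)=\Ext^1(\OO_X,E)$ for de Rham cohomology.

A simple holonomic module is the minimal extension $\iota_{!*}L$ of an irreducible connection $L$ on a smooth irreducible locally closed subvariety. We call $L$ its \emph{generic connection}. The transform $\FL$ takes modules on $S\times\A^N_\xi$ to modules on $S\times\A^N_z$ by $\xi_j\mapsto\partial/\partial z_j$ and $\partial/\partial\xi_j\mapsto-z_j$. A \emph{pseudo-reflection} is an automorphism $T$ with $\rank(T-1)=1$; it may be unipotent. Its \emph{mirror} is $\ker(T-1)$.

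\vspace{1em}
\noindent\underline{Assumption}

The columns of $A$ are distinct and generate $\Z^n$.

\section{Review on mixed twistor $\DD$-modules (after T.~Mochizuki)}\label{SecReview}

Let $\MTM(X)$ be the abelian category of algebraic mixed twistor $\DD$-modules on $X$ with KMS spectra in $\R\times\sqrt{-1}\R$. We use it only through the following statement. For pure objects see \cite[Theorems 18.1.1 and 19.4.1]{Mo1}, and for mixed objects and the operations see \cite[Chapters 7, 11 and 14]{Mo2}.

\begin{thm}[Mochizuki]\label{thm:Mochizuki}
There is an exact faithful $\C$-linear functor $\Xi$ from $\MTM(X)$ to holonomic $\DD_X$-modules with the following properties.
\begin{enumerate}
\item[\rm(M1)] The operations $f_*,f_!,f^*,f^!,\boxtimes$ and the usual adjunctions lift to $D^b\MTM$. They commute with external product by an object of $\MTM({\rm pt})$.
\item[\rm(M2)] Every object has a finite increasing weight filtration $W$, for which all morphisms are strict. For each $w\in\Z$, $\Xi$ is an equivalence from the pure objects of weight $w$ to the semisimple holonomic modules.
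\item[\rm(M3)] If $f$ is projective and $\TT$ is pure of weight $w$, then $f_*\TT\simeq\bigoplus_i(H^if_*\TT)[-i]$, and $H^if_*\TT$ is pure of weight $w+i$.
\item[\rm(M4)] An external product of pure objects is pure, and the weights add. Let $f:Y\to X$, $e=\dim Y-\dim X$, and let $\TT$ be pure of weight $w$. If $f$ is smooth or $\Xi\TT$ is a connection, then $f^*\TT[e]$ is pure of weight $w+e$.
\end{enumerate}
\end{thm}

We call $\TT$ a \emph{lift} of $\Xi\TT$, and write ${\bf 1}_w$ for the pure lift of weight $w$ of $\C$ on a point.

Since $\Xi$ is exact and faithful, it detects isomorphisms and the vanishing of cohomology objects. Hence minimal extensions and Kashiwara's equivalence lift to $\MTM$. The latter preserves weights by (M3). An object whose underlying module is simple is pure, by (M2). Finally, apply (M4) to the diagonal. On lifts of connections, tensor product with a pure lift of a connection is then an exact functor which shifts all weights by the same integer.

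\section{Accessory parameters I: extensions of weight one}\label{SecWeight}

For a smooth curve $C$ and a point $p$ of its smooth completion $\overline C$, let $K_p\simeq\C(\!(t)\!)$ be the completed local field.

\begin{defn}
Let $E$ be a connection on an irreducible variety $U$. A class in $H^1(U,E)$ is \emph{formally trivial} if it vanishes in $H^1(K_p,\varphi^\circ E)$ for every morphism $\varphi:C\to U$ from a smooth curve and every $p\in\overline C\setminus C$. These classes form a subspace $\Hft(U,E)$. For an irreducible connection $L$ we put
\begin{equation}
\acc(L)=\dim\Hft(U,\End L),
\end{equation}
and we call $L$ \emph{rigid} if $\acc(L)=0$.
\end{defn}

The elements of $H^1(U,\End L)=\Ext^1(L,L)$ are the first order deformations of $L$, so $\acc(L)$ counts those which keep every formal type. By Proposition \ref{prop:equiv} below, one general curve suffices to test this. It also shows that rigidity in our sense is cohomological rigidity as in \cite{Ka} and \cite{EG}, and that on $\PP^1$ the index of rigidity is $2-\acc(L)$. We now introduce a notion which makes no reference to singularities.

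\begin{defn}
Let $M_0,M_1$ be semisimple holonomic modules on $X$, with pure lifts $\TT_0,\TT_1$ of weights $w,w+1$. We denote by $\Eone(M_1,M_0)$ the image of
\begin{equation}
\Xi:\Ext^1_{\MTM(X)}(\TT_1,\TT_0)\longrightarrow\Ext^1(M_1,M_0),
\end{equation}
and say that its elements are \emph{of weight one}.
\end{defn}

Taking external products with the objects ${\bf 1}_k$, we see that this subspace is independent of $w$. By (M2) it is independent of the lifts, and it is preserved by pull-back and push-out along any morphisms of semisimple modules. The next lemma is a variant of the usual proof that minimal extension preserves purity \cite[\S5.3]{BBD}.

\begin{lem}\label{lem:minimal}
Let $\iota:U\to X$ be a locally closed immersion and let $L_0,L_1$ be semisimple holonomic modules on $U$. Then restriction is a bijection
\[
\Eone(\iota_{!*}L_1,\iota_{!*}L_0)\overset{\sim}{\longrightarrow}\Eone(L_1,L_0).
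\]
\end{lem}

\begin{proof}
An extension of $\iota_{!*}L_1$ by $\iota_{!*}L_0$ has no submodule or quotient supported on the boundary $\overline U\setminus U$. It is therefore the minimal extension of its restriction, and it splits if its restriction does. This proves injectivity, even on the whole of $\Ext^1$.

Let $\TT\in\MTM(U)$ have weights $w$ and $w+1$, and put $\mathcal G=\iota_{!*}\TT$. The subobject $W_{w-1}\mathcal G$ and the quotient $\mathcal G/W_{w+1}\mathcal G$ are supported on the boundary, so they vanish. Hence $W_w\mathcal G$ and $\mathcal G/W_w\mathcal G$ are pure, and therefore semisimple. A summand of either one supported on the boundary would be a subobject or a quotient of $\mathcal G$. Thus they are the minimal extensions of $W_w\TT$ and $\TT/W_w\TT$, which proves surjectivity.
\end{proof}

Let $E$ be a semisimple connection on an irreducible variety $U$ of dimension $d$, and let $\EE$ be its pure lift of weight $d$. If $a:U\to{\rm pt}$, then $H^1(U,E)=\Xi H^{1-d}a_*\EE$ carries a weight filtration. Choose a smooth projective compactification $j:U\to\overline U$ whose boundary is a divisor, and let $\bar a:\overline U\to{\rm pt}$.

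\begin{lem}\label{lem:IH}
One has
\[
\Eone(\OO_U,E)={\rm Im}\big(\Ext^1(\OO_{\overline U},j_{!*}E)\to H^1(U,E)\big)=W_1H^1(U,E).
\]
\end{lem}

\begin{proof}
The object $\TT=j_{!*}\EE$ is pure of weight $d$, and $\bar a^*{\bf 1}_1[d]$ is a pure lift of $\OO_{\overline U}$ of weight $d+1$. Adjunction and (M3) give a surjection
\[
\Ext^1(\bar a^*{\bf 1}_1[d],\TT)=\Hom({\bf 1}_1,\bar a_*\TT[1-d])\longrightarrow\Hom({\bf 1}_1,H^{1-d}\bar a_*\TT).
\]
As $H^{1-d}\bar a_*\TT$ is pure of weight $1$, (M2) identifies the target with $\Ext^1(\OO_{\overline U},j_{!*}E)$. So every class in this group is of weight one, and Lemma \ref{lem:minimal} gives the first equality.

The module $j_*E$ has no submodule supported on the boundary. Hence $W_{d-1}j_*\EE=0$, and the semisimple object $W_dj_*\EE$ equals $\TT$. The quotient $\mathcal Q=j_*\EE/\TT$ thus has weights $\ge d+1$. In the exact sequence
\[
H^{1-d}\bar a_*\TT\longrightarrow H^{1-d}a_*\EE\longrightarrow H^{1-d}\bar a_*\mathcal Q,
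\]
the first term is pure of weight $1$ and the last has weights $\ge2$. This gives the second equality.
\end{proof}

The following two lemmata are standard. For the first, compare \cite[\S4]{BE}.

\begin{lem}\label{lem:curve}
If $U$ is a curve, the subspace in Lemma \ref{lem:IH} is $\Hft(U,E)$.
\end{lem}

\begin{proof}
Put $Q=j_*E/j_{!*}E$. The subspace is the kernel of the composite
\[
H^1(U,E)\longrightarrow\bigoplus_pH^1(K_p,E)\longrightarrow\bigoplus_pQ_p/\partial_tQ_p,
\]
so it suffices to see that the second map is bijective. By the Levelt--Turrittin theorem, $E\otimes K_p$ is a sum of two parts. One has no trivial subquotient and contributes to neither side. The other is $(K_p^k,\,d+B\,dt/t)$ with $B$ nilpotent, and for it the residue identifies both sides with ${\rm Coker}\,B$.
\end{proof}

\begin{lem}\label{lem:Lefschetz}
Embed $U$ as a locally closed subvariety of $\PP^s$, and let $C$ be its intersection with a general linear subspace of codimension $d-1$. Then $H^1(U,E)\to H^1(C,E|_C)$ is injective.
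\end{lem}

\begin{proof}
Restriction to a dense open set is injective on $H^1$, so we may suppose that $U$ is affine. By induction it suffices to cut by one general hyperplane $i:H\to\PP^s$, when $d\ge2$. The direct image $M$ of $E$ on $\PP^s$ is a holonomic module, and $H$ is non-characteristic for it. Hence $i^*M[-1]$ is the direct image of $E|_{U\cap H}$. The kernel of the restriction is therefore a quotient of $H^{1-d}_c(\PP^s\setminus H,M)$. This group vanishes because $\PP^s\setminus H$ is affine and $1-d<0$.
\end{proof}

\begin{prop}\label{prop:equiv}
Let $L$ be an irreducible connection on $U$, with $\dim U\ge1$. For $\eta\in\Ext^1(L,L)$ the following are equivalent.
\begin{enumerate}
\item[\rm(1)] $\eta$ is of weight one.
\item[\rm(2)] $\eta$ is formally trivial.
\item[\rm(3)] The restriction of $\eta$ to one general curve $C$ as in Lemma \ref{lem:Lefschetz} is formally trivial.
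\end{enumerate}
\end{prop}

\begin{proof}
The connection $E=\End L$ is semisimple. The isomorphism $\Ext^1(L,L)\to H^1(U,E)$ is given by tensoring with $L^\vee$ and pulling back along $\OO_U\to E$. Its inverse is given by tensoring with $L$ and pushing out along $E\otimes L\to L$. Both preserve classes of weight one, so $\Eone(L,L)$ corresponds to $\Eone(\OO_U,E)$.

By (M4), pull-back to a curve preserves classes of weight one. So (1) implies (2) by Lemma \ref{lem:curve}. Clearly (2) implies (3).

Let $\varphi:C\to U$ be the inclusion. The restriction $H^1(U,E)\to H^1(C,E|_C)$ is induced by $\EE\to\varphi_*\varphi^*\EE$, and $\varphi^*\EE[1-d]$ is pure of weight $1$. This restriction is thus strict for $W$, and it is injective. If (3) holds, the image of $\eta$ lies in $W_1$ by Lemmata \ref{lem:IH} and \ref{lem:curve}. Hence $\eta\in W_1H^1(U,E)$, which is (1).
\end{proof}

For a simple holonomic module $M$ with generic connection $L$, we put $\acc(M)=\acc(L)$. Lemma \ref{lem:minimal} and Proposition \ref{prop:equiv} give the formula
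\begin{equation}\label{basic}
\acc(M)=\dim\Eone(M,M).
\end{equation}
(Both sides are zero if $M$ is supported at a point.) In particular, $\acc(L)$ does not change when $U$ is shrunk.

\begin{cor}\label{cor:properties}
Let $L$ be an irreducible connection on $U$.
\begin{enumerate}
\item[\rm(1)] Tensoring with a connection of rank one does not change $\acc(L)$. If $L$ has rank one, then $\acc(L)=b_1(\overline U)$.
\item[\rm(2)] If $\varphi:Y\to U$ is dominant, then $\acc(L)\le\dim\Hft(Y,\varphi^\circ\End L)$.
\item[\rm(3)] Suppose that $U$ is open in $\PP^N$ and that $L$ is regular and rigid, with monodromy $\rho$. Let $\gamma_1,\dots,\gamma_s$ be meridians of the hypersurfaces contained in $\PP^N\setminus U$. Let $\mathcal R$ be the variety of representations $\rho'$ of $\pi_1(U)$ such that $\rho'(\gamma_i)$ is conjugate to $\rho(\gamma_i)$ for each $i$. Then the conjugacy class of $\rho$ is a connected component of $\mathcal R$.
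\end{enumerate}
\end{cor}

\begin{proof}
(1) A twist does not change $\End L$. In rank one, apply Lemma \ref{lem:IH} to $E=\OO_U$.

(2) Pull-back preserves formal triviality. To see that it is injective, restrict to a subvariety of $Y$ which is finite \'etale over an open subset of $U$, and take the trace.

(3) A tangent vector to $\mathcal R$ at $\rho$ is a cocycle whose restriction to each $\langle\gamma_i\rangle$ is a coboundary. Its class is formally trivial on a general line, so it vanishes by Proposition \ref{prop:equiv}. Hence the conjugacy class of $\rho$ is open in $\mathcal R$. It is closed because $\rho$ is irreducible.
\end{proof}

\section{Accessory parameters II: integral transforms}\label{SecFourier}

Let $p,q$ be the projections from $S\times\A^N_\xi\times\A^N_z$ to $S\times\A^N_\xi$ and $S\times\A^N_z$. Up to a fixed shift,
\begin{equation}\label{kernel}
\FL(M)=q_*\big(p^*M\otimes\OO e^{z\cdot\xi}\big).
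\end{equation}
We choose a pure lift of the kernel $\OO e^{z\cdot\xi}$. By (M1), the same formula then defines a functor $\FL$ on $D^b\MTM$, which commutes with $\Xi$ and with $\boxtimes{\bf 1}_1$. It restricts to an exact functor on $\MTM$, because $\FL$ is exact on holonomic modules.

\begin{thm}\label{thm:Fourier}
Let $S$ be a smooth variety and let $M$ be a simple holonomic module on $S\times\A^N$. Then $\FL$ induces an isomorphism $\Eone(M,M)\simeq\Eone(\FL M,\FL M)$. In particular,
\[
\acc(\FL M)=\acc(M),
\]
and $\FL M$ is rigid if and only if $M$ is rigid.
\end{thm}

\begin{proof}
Let $\TT_0$ be a pure lift of $M$. A class $\eta\in\Eone(M,M)$ comes from an exact sequence
\[
0\longrightarrow\TT_0\longrightarrow\TT\longrightarrow\TT_0\boxtimes{\bf 1}_1\longrightarrow0.
\]
The module $\FL M$ is simple, so its lift $\FL\TT_0$ is pure, say of weight $w$. Then $\FL\TT$ is an extension of the pure object $(\FL\TT_0)\boxtimes{\bf 1}_1$, of weight $w+1$, by $\FL\TT_0$. Thus $\FL(\eta)$ is of weight one. The same argument applies to the inverse transform, whose kernel is $\OO e^{-z\cdot\xi}$. We conclude by (\ref{basic}).
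\end{proof}

Let $M$ be simple on $S\times\A^1$, and suppose that $\FL M$ is not supported on $S\times\{0\}$. Multiply the generic connection of $\FL M$ by $z^{-\mu}$, take the minimal extension, and apply $\FL^{-1}$. The result is the middle convolution ${\rm mc}_\mu(M)$; this is the definition of \cite{Ar}, with parameters in $S$. Theorem \ref{thm:Fourier} and Corollary \ref{cor:properties}(1) give the following.

\begin{cor}
One has $\acc({\rm mc}_\mu M)=\acc(M)$. Any module obtained from $\OO_{\A^N}$ by middle convolutions, partial Fourier--Laplace transforms, twists of rank one and birational changes of its support is rigid.
\end{cor}

Next let $p,q$ be the projections from the incidence variety to $\PP^s$ and to its dual, with $s\ge2$, and put $R=q_*p^*[s-1]$. Call a module \emph{constant} if it is a direct sum of copies of $\OO$. Brylinski \cite[Th\'eor\`eme 5.5]{Br} proved the following for regular holonomic modules. The modules $H^iR(M)$ are constant for $i\ne0$. Modulo constant modules, $H^0R$ is an equivalence of categories, whose inverse is the same transform in the other direction. So if $M$ is simple and non-constant, $H^0R(M)$ has exactly one non-constant composition factor $M^\flat$.

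\begin{prop}\label{prop:Radon}
One has $\acc(M^\flat)=\acc(M)$. In particular, let $X\subsetneq\PP^s$ be smooth, connected and projective, and let $\mathbb V$ be the local system of vanishing cohomology of its smooth hyperplane sections. If $\mathbb V\neq0$, then $\acc(\mathbb V)=b_1(X)$.
\end{prop}

\begin{proof}
Let $0\to\TT_0\to\TT\to\TT_1\to0$ lift a class in $\Eone(M,M)$. By (M3) and (M4), the objects $H^0R\TT_0$ and $H^0R\TT_1$ are pure of consecutive weights. The long exact sequence shows that $H^0R\TT$ has two graded pieces, of these weights, and that each lifts the direct sum of $M^\flat$ and a constant module. Pull-back and push-out then give a class in $\Eone(M^\flat,M^\flat)$, which corresponds to the given class under Brylinski's equivalence. These self-extensions have no constant composition factor, so they split modulo constant modules only if they split. Hence $\acc(M)\le\acc(M^\flat)$, and equality holds by symmetry.

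If $M$ is the direct image of $\OO_X$, then $H^0R(M)$ is generically the sum of $\mathbb V$ and a constant local system. As $\mathbb V$ has no invariants, it is the generic local system of $M^\flat$.
\end{proof}

\begin{exa}
The invariance concerns tangent spaces, and it does not extend to the moduli spaces themselves. Let $X$ be a smooth plane cubic. Then $\mathbb V$ is the two-dimensional representation of $\mathfrak S_3$, and $\acc(\mathbb V)=2$. The connection $\OO_X$ moves in a two-dimensional family, but $\mathbb V$ does not move at all.

Indeed, the dual plane is the quotient by $\mathfrak S_3$ of the abelian surface $B$ of collinear triples on $X$. A local system with the local monodromy of $\mathbb V$ is therefore a representation of $H_1(B,\Z)\rtimes\mathfrak S_3$. If it is irreducible of rank two, then $H_1(B,\Z)$ acts by characters which are fixed by a $3$-cycle. There are finitely many such characters, and hence finitely many such local systems. For other isolated points with non-zero tangent space, see \cite{dJEG}.
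\end{exa}

\section{Rigidity of GKZ systems}\label{SecGKZ}

The torus $\Gm^n$ acts on $\A^N_\xi$ with weights $\ba(j)$. Its vector fields are $\theta_i=\sum_ja_{ij}\xi_j\,\partial/\partial\xi_j$. By (\ref{GKZ}), the module $N_A(c)=\FL^{-1}M_A(c)$ is defined by the operators
\begin{equation}\label{dualGKZ}
\theta_i+\sum_ja_{ij}-c_i,\qquad \xi^u-\xi^v\quad(Au=Av).
\end{equation}
It is supported on the affine toric variety of $A$. This variety is the union of the orbits $O_F$, where $F$ runs over the faces of the cone spanned by $A$. We identify a face with the set of indices of the columns lying on it. Then $O_F$ is a subtorus of $\Gm^F\times\{0\}$. Recall that $c$ is \emph{non-resonant} if $c\notin\Z^n+\sum_{j\in F}\C\ba(j)$ for every proper face $F$. The following lemma is well known (cf.\ \cite{Ho}, \cite{SW}).

\begin{lem}\label{lem:factors}
Every composition factor of $N_A(c)$ is the minimal extension of a rank one connection on some $O_F$. Exactly one factor belongs to the dense orbit $\Gm^n$, and its generic connection is $\OO x^c$. If $c$ is non-resonant, there is no other factor.
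\end{lem}

\begin{proof}
The module $N_A(c)$ is a sum of joint eigenspaces of $\theta$, with eigenvalues in $c+\Z^n$. The same is then true of a composition factor $M$. So the support of $M$ is stable under the torus, and it is the closure of some $O_F$.

On the open set $\{\xi_j\ne0\ (j\in F)\}$, choose monomial coordinates in which $O_F$ is defined by $u_1=\dots=u_k=1$ and $\xi_j=0$ $(j\notin F)$, the $u_l$ being invariant. By Kashiwara's equivalence, the sections of $M$ killed by these equations form a simple $\DD_{O_F}$-module. It contains a joint eigenvector of the invariant vector fields of $O_F$. It is therefore a connection of rank one.

Let $\lambda$ be an integral linear form vanishing on $F$. It acts on these sections, through $\lambda(\theta)$, by the integer $-\sum_j\lambda(\ba(j))$. Hence $\lambda(c)\in\Z$ for all such $\lambda$, and $c$ is resonant if $F$ is proper. The assertion on the dense orbit follows by restricting (\ref{dualGKZ}) to $\Gm^N$.
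\end{proof}

We write $I_A(c)$ for the Fourier--Laplace transform of the factor belonging to the dense orbit. It depends only on $c$ modulo $\Z^n$, and it equals $M_A(c)$ if $c$ is non-resonant.

Each $O_F$ is a rational variety. By Corollary \ref{cor:properties}(1), all the factors in Lemma \ref{lem:factors} are rigid. Theorem \ref{thm:Fourier} and Corollary \ref{cor:properties}(3) now give the result.

\begin{thm}\label{thm:GKZrigid}
For every $A$ and every $c\in\C^n$, each composition factor of $M_A(c)$ is rigid. In particular, $M_A(c)$ is rigid if $c$ is non-resonant. If $M_A(c)$ is moreover regular, then every continuous deformation of its monodromy which fixes the local monodromies along the singular hypersurfaces in $\PP^N$ stays in one conjugacy class.
\end{thm}

\begin{exa}
Choose a splitting $\Gm^N\simeq\Gm^n\times\Gm^{N-n}$ whose first factor is the torus acting on the variables $z$. On $\Gm^N$ one has $M_A(c)\simeq\OO x^{-c}\boxtimes H$, where $H$ is the hypergeometric system in the $N-n$ classical variables. By Corollary \ref{cor:properties}(2), each composition factor of $H$ is rigid. This covers the irreducible Appell and Horn systems, the four Lauricella systems in any number of variables, and the confluent systems of this form.
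\end{exa}

\section{Riemann's problem I: geometry of the discriminant}\label{SecDisc}

Put $V=\C^N$, and let $X\subset\PP(V^*)$ be a smooth irreducible locally closed subvariety of dimension $m\ge1$. A point $z\in V$ defines a section $h_z$ of $\OO_X(1)$. We assume that $V$ is $5$-jet ample, that is,
\begin{equation}\label{jet}
V\longrightarrow\bigoplus_i\OO_X(1)/\mm_{x_i}^{k_i}\OO_X(1)\ \text{ is onto for distinct $x_i\in X$ whenever }\sum_ik_i\le6.
\end{equation}
Put $\Lambda_x=\{z\mid h_z\in\mm_x^2\}$, and let $\nabla$ be the closure of $\bigcup_x\Lambda_x$. This is an irreducible hypersurface, since a general member of $\Lambda_x$ has a Morse singularity at $x$. We study
\begin{equation}
\Omega=V\setminus(\nabla\cup D)
\end{equation}
in two cases.

\vspace{0.7em}
\noindent\underline{Case 1} $X$ is projective and $D=\varnothing$.

\vspace{0.7em}
\noindent\underline{Case 2} The matrix $A$ is \emph{large}. By this we mean that $n=m+1\ge2$ and that, in a suitable basis of $\Z^n$, one has $\ba(j)=(1,\ca(j))$ with
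\begin{equation}\label{large}
\{\ca(1),\dots,\ca(N)\}\supset\Sigma=\{u\in\Z^m_{\ge0}\mid u_1+\dots+u_m\le5\}.
\end{equation}
For example, the lattice points of any sufficiently large multiple of an $m$-dimensional lattice polytope give a large matrix. We take $X=\Gm^m$ and $h_z=\sum_jz_jx^{\ca(j)}$. Condition (\ref{jet}) holds, because polynomials of degree $\le k$ interpolate jets with $\sum k_i\le k+1$.

For a proper face $F$ of the Newton polytope, let $\nabla_F$ be the closure of the set of $z$ such that $\sum_{j\in F}z_jx^{\ca(j)}=0$ is singular in $X$. It depends only on $z_F=(z_j)_{j\in F}$. Let $D$ be the union of those $\nabla_F$ which are hypersurfaces, and let $\Delta_F$ be their equations. Then $\nabla$ is the $A$-discriminant, and $\nabla\cup D$ is the zero set of the principal $A$-determinant \cite[Chapter 10]{GKZ}. The system $M_A(c)$ is a regular connection on $\Omega$.

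\vspace{0.7em}
In Case 2 we shall use two consequences of (\ref{large}).
\begin{enumerate}
\item[(a)] The monomials outside a proper face interpolate jets with $\sum k_i\le5$.
\item[(b)] The projection $\Lambda_x\to\C^B$ is onto if $B$ is a union of two proper faces. The same holds if $B$ is the set on which a non-zero linear form takes its two lowest values among the $\ca(j)$.
\end{enumerate}
To prove them, use the barycentric coordinates $(5-\sum u_l,u_1,\dots,u_m)$ on $\Sigma$. Lower bounds on them with sum $k$ define a translate of the set of exponents of degree $\le5-k$. A proper face misses some vertex of $\Sigma$, and hence every point whose coordinate at that vertex is $\ge1$. This gives (a) and the first half of (b). For the second half, take a point whose coordinate at a highest vertex is $\ge2$. Moving one or two units to a lowest vertex gives two distinct lower values, so the point is not in $B$.

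Let $Z_\infty\subset V$ be the set of limits of sequences $z_k\in\Lambda_{x_k}$ for which $x_k$ leaves every compact subset of $X$. It is a closed algebraic cone, and it is empty in Case 1. If $z\notin Z_\infty$ and $z'$ is close to $z$, then every singular point of $\{h_{z'}=0\}$ is close to a singular point of $\{h_z=0\}$.

\begin{lem}\label{lem:infinity}
In Case 2, $Z_\infty$ is contained in the union of all the $\nabla_F$, and $Z_\infty\cap\Lambda_x$ has codimension $\ge2$ in $\Lambda_x$ for each $x$.
\end{lem}

\begin{proof}
The condition $z\in\Lambda_x$ says that $\sum_j\lambda(\ca(j))z_jx^{\ca(j)}=0$ for every affine function $\lambda$. Let $z\in Z_\infty$. By the curve selection lemma, these equations have a solution $(x(t),z(t))$ with $z(0)=z$ and $x(t)=t^w(y+O(t))$, where $w\in\Z^m\setminus\{0\}$ and $y\in X$. Let $F$ and $G$ be the sets of $j$ for which $\langle w,\ca(j)\rangle$ takes its lowest and its second lowest value. The leading terms give
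\begin{equation}\label{leading}
\sum_{j\in F}\lambda(\ca(j))z_jy^{\ca(j)}=0\ \ \text{for all }\lambda,\qquad
\sum_{j\in G}\lambda(\ca(j))z_jy^{\ca(j)}=0\ \ \text{if }\lambda|_F=0.
\end{equation}
The first equations show that $z\in\nabla_F$.

Let $e$ be the dimension of the affine span of $F\cup G$. For fixed $y$, (\ref{leading}) imposes $(\dim F+1)+(e-\dim F)=e+1$ independent linear conditions on $z_{F\cup G}$. The solution space depends only on the ratios $y^{\ca(j)-\ca(j')}$ with $j,j'$ both in $F$ or both in $G$. These ratios vary in dimension $e-1$, because $F$ and $G$ lie on different levels of $w$. So $z_{F\cup G}$ lies in a fixed subvariety of $\C^{F\cup G}$ of codimension $\ge2$. There are finitely many pairs $(F,G)$, and (b) completes the proof.
\end{proof}

We call a point $z\in\nabla\setminus Z_\infty$ \emph{ordinary} if it has one of the following types.
\begin{enumerate}
\item[(i)] $z\notin D$, and $\{h_z=0\}$ has exactly one singular point, which is Morse.
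\item[(ii)] $z\notin D$, and $\{h_z=0\}$ has exactly one singular point, of type $A_2$.
\item[(iii)] $z\notin D$, and $\{h_z=0\}$ has exactly two singular points, both Morse.
\item[(iv)] $z$ is a smooth point of $D$, and $\{h_z=0\}$ has exactly one singular point, which is Morse.
\end{enumerate}
By (\ref{jet}), $V$ deforms these singularities versally. A Morse point $x$ gives a smooth branch of $\nabla$ with conormal direction $x\in\PP(V^*)$. Consequently, $\nabla\cup D$ is smooth in type (i), and it is the product of a cusp and a smooth germ in type (ii). In types (iii) and (iv) it is a normal crossing of two branches. For (iv), note that $x$ has no zero coordinate, whereas $\Delta_F$ involves only $z_F$.

\begin{lem}\label{lem:ordinary}
In both cases the following hold.
\begin{enumerate}
\item[\rm(1)] For each $x\in X$, the non-ordinary points of $\Lambda_x$ lie in a closed cone of codimension $\ge2$.
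\item[\rm(2)] The points of type {\rm(ii)} form a non-empty connected set. So do the points of type {\rm(iii)}, and the points of type {\rm(iv)} on a given component of $D$.
\item[\rm(3)] There is $z\notin D\cup Z_\infty$ such that $\{h_z=0\}$ has exactly one singular point, of type $A_4$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Besides $Z_\infty$, we must consider the following subsets of $\Lambda_x$.
\begin{itemize}
\item The singularity at $x$ is neither Morse nor $A_2$. This has codimension $\ge2$ in the space of $3$-jets.
\item There are two further singular points. By (\ref{jet}) for $(k_i)=(2,2,2)$, the codimension is at least $2(m+1)-2m=2$.
\item There is a further singular point, and one of the two is not Morse. By (\ref{jet}) for $(k_i)=(3,2)$, the codimension is at least $(m+2)-m=2$.
\item The point $z$ is singular on $D$. The codimension is $\ge2$ by (b).
\item The point $z$ lies on a component $\nabla_F$ of $D$, and either $x$ is not Morse or there is a further singular point. The first condition has codimension one by (b). For fixed $z_F$, the second has codimension $\ge1$ by (a).
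\end{itemize}

(2) Consider the pairs $(x,z)$ with $z\in\Lambda_x$ and degenerate Hessian at $x$, the triples $(x,x',z)$ with $x\neq x'$ and $z\in\Lambda_x\cap\Lambda_{x'}$, and the pairs $(x,z)$ with $z\in\Lambda_x\cap\nabla_F$. By (\ref{jet}), (b) and the irreducibility of the symmetric determinant, these are three irreducible varieties. For fixed $x$, each sweeps out a hypersurface of $\Lambda_x$; for the triples this holds because $x'$ is in general a Morse point. By (1), a dense open subset of each variety gives points of the corresponding type. The assertion follows.

(3) Take local coordinates $u_l$ at a point $x$, and $z_1\in V$ with $h_{z_1}\equiv u_2^2+\dots+u_m^2$ modulo $\mm_x^6$. By (\ref{jet}), the system $V'=\{z\mid h_z\in\mm_x^5\}$ maps onto $\mm_x^5/\mm_x^6$ and has no base point other than $x$. A general $z\in\C z_1+V'$ therefore has an $A_4$ singularity at $x$, and by Bertini's theorem it has no other. In Case 2, $V'\to\C^F$ is onto for every proper face $F$, by (a). So $z$ lies on no $\nabla_F$, and Lemma \ref{lem:infinity} gives $z\notin D\cup Z_\infty$.
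\end{proof}

\section{Riemann's problem II: local systems with a pseudo-reflection}\label{SecLevelt}

Let $L$ be an irreducible local system of rank $r\ge2$ on $\Omega$, whose local monodromy around $\nabla$ is a pseudo-reflection. At a point of type (ii) or (iii), the local fundamental group has two standard generators, both of which are meridians of $\nabla$.

\begin{lem}\label{lem:mirrors}
At every point of type {\rm(ii)} or {\rm(iii)}, the two generators have different mirrors.
\end{lem}

\begin{proof}
Call such a point \emph{degenerate} if the two mirrors agree, that is, if the local invariants have dimension $r-1$. By Lemma \ref{lem:ordinary}(2), for each of the two types either all points are degenerate or none is.

Near the point of Lemma \ref{lem:ordinary}(3), $\nabla$ is the product of a smooth germ and the discriminant of the versal deformation of $A_4$. The local fundamental group is the braid group $\langle\sigma_1,\dots,\sigma_4\rangle$. Adjacent generators meet at points of type (ii), and the other pairs meet at points of type (iii). Let $H_i$ be the mirror of $\sigma_i$. If type (ii) is degenerate, then $H_1=H_2=H_3$, so type (iii) is degenerate. If type (iii) is degenerate, then $H_3=H_1=H_4$, so type (ii) is degenerate. It remains to exclude the case in which both are.

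By Lemma \ref{lem:ordinary}(1), there is a two-dimensional subspace $\Pi\subset\Lambda_x$ all of whose non-zero points are ordinary. Let $S\subset\Pi$ be the unit sphere. Near each point of $S$, all meridians of $\nabla$ have the same mirror, and the local fundamental group preserves it. For type (iv) this holds because that group is abelian. These mirrors define local subsystems of $L$ of corank one, which are compatible as the point moves along $S$. Since $S$ is compact, they glue to a subsystem of $L$ on $\mathcal N\cap\Omega$, for some neighbourhood $\mathcal N$ of $S$ in $V$.

Now $\mathcal N$ contains the unit sphere $S'$ of a general two-dimensional subspace of $V$ close to $\Pi$. By Zariski's theorem, $\pi_1(S'\cap\Omega)\to\pi_1(\Omega)$ is onto. So $L$ has a subsystem of rank $r-1\ge1$, which contradicts irreducibility.
\end{proof}

At a point of type (iv) on $\nabla_F$, the monodromies $T$ around $\nabla$ and $T_F$ around $\nabla_F$ commute. So $T_F$ acts on the line ${\rm Im}(T-1)$ by a scalar, which depends only on $F$ by Lemma \ref{lem:ordinary}(2). After multiplying $L$ by a suitable product $\prod_F\Delta_F^{s_F}$, we may therefore assume that
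\begin{equation}\label{crossing}
(T_F-1)(T-1)=0\qquad\text{at every point of type (iv).}
\end{equation}
Let $P$ be the intersection complex of $L$ on $V$. We denote its singular support by $\MS(P)$.

\begin{lem}\label{lem:local}
Near an ordinary point, $\MS(P)$ is contained in the union of the zero section and the conormal varieties of $\nabla$ and $D$. The conormal variety of $\nabla$ has multiplicity one.
\end{lem}

\begin{proof}
The multiplicity along a hypersurface with local monodromy $T$ is $\rank(T-1)$. It remains to show that the multiplicity $\mu$ along the stratum of codimension two is zero. We may pass to a transversal plane.

At a normal crossing, $\mu$ is the rank of the product of the two operators $T-1$ \cite{GGM}. This settles type (iv), by (\ref{crossing}). In types (ii) and (iii) the plane curve has multiplicity two. Kashiwara's index formula then gives
\[
\dim H^{-2}(P_0)-\dim H^{-1}(P_0)=r-2+\mu
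\]
for the stalk $P_0$ at the singular point. Here $H^{-2}(P_0)$ is the space of local invariants, which has dimension $r-2$ by Lemma \ref{lem:mirrors}. As $\mu\ge0$, we get $\mu=0$.
\end{proof}

We have no information on $P$ at the points which are not ordinary. The next lemma shows that none is needed. It is a form of the principle that components of a characteristic variety interact only in codimension one \cite{KK}.

\begin{lem}\label{lem:Hartogs}
Let $K$ be a simple perverse sheaf on a smooth variety. Let $Y$ be a smooth irreducible locally closed subvariety of codimension $e\ge2$ whose conormal variety is a component of $\MS(K)$. Suppose that, for general $y\in Y$, the other components meet the conormal space of $Y$ at $y$ in codimension $\ge2$. Then the support of $K$ is $\overline Y$.
\end{lem}

\begin{proof}
Restrict $K$ to a normal slice at a general point $y$, and shift so as to obtain a perverse sheaf $K'$ on $(\C^e,0)$. Let $i$ be the inclusion of the origin. If $\overline Y$ were a proper subset of the support of $K$, the cosupport condition for a simple perverse sheaf would give $H^0(i^!K')=0$.

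Let $G=\mu_0(K')[e]$ be the shifted microlocalisation at the origin. It is a perverse sheaf on the conormal space $\C^e$, and $H^{-e}(\C^e,G)=H^0(i^!K')$ \cite[\S4.3, \S10.3]{KS}. Let $Z\subset\C^e$ be the intersection with the other components. Outside $Z$, $G$ is a non-zero local system placed in degree $-e$ \cite[\S6.4, \S6.6]{KS}. Since $\C^e\setminus Z$ is simply connected, $H^{-e}(\C^e\setminus Z,G)\neq0$. Since $G$ is perverse and $\dim Z\le e-2$, one has $H^{1-e}_Z(\C^e,G)=0$. Hence $H^{-e}(\C^e,G)\neq0$, and the support is $\overline Y$.
\end{proof}

Let $Y\subset V^*\setminus\{0\}$ be the cone over $X$.

\begin{prop}\label{prop:inverse}
Under {\rm(\ref{crossing})}, $P$ is the Fourier transform of the minimal extension of a rank one local system on $Y$.
\end{prop}

\begin{proof}
The set $\Omega$ is a cone, so $P$ is monodromic. Its inverse Fourier transform $K$ is a simple perverse sheaf on $V^*$, with the same characteristic cycle in $V\times V^*$. Under the Riemann--Hilbert correspondence this transform agrees with $\FL^{-1}$. For these facts see \cite[\S\S6--7]{Br}.

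By biduality, the conormal variety of $\nabla$ is the conormal variety of $Y$. Its fibre at a point $y$ over $x\in X$ is $\Lambda_x$. Let $z\in\Lambda_x$ be ordinary. The covector $y$ is non-zero, and it is not conormal to $D$ at $z$. So by Lemma \ref{lem:local}, no other component of $\MS(K)$ passes through $(y,z)$. Lemmata \ref{lem:ordinary}(1) and \ref{lem:Hartogs} now show that $K$ has support $\overline Y$. Its generic rank there is the multiplicity of the conormal variety, which is one.

Suppose that this rank one local system had non-trivial monodromy around a divisor $B\subset Y$. Then the conormal variety of $B$ would be another component of $\MS(K)$. It would contain the whole of $\Lambda_x$ over a general point of $B$, which we have just excluded. Hence the local system extends to $Y$.
\end{proof}

In Case 2, $Y$ is the dense orbit $\Gm^n$. The transforms in Proposition \ref{prop:inverse} are then those which correspond to the modules $I_A(c)$ of \S\ref{SecGKZ}. We write $L_A(c)$ for the local system of solutions of $I_A(c)$ on $\Omega$. For non-resonant $c$ it is the local system of solutions of $M_A(c)$.

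\begin{thm}\label{thm:Levelt}
Let $A$ be large, and let $L$ be an irreducible local system of rank $\ge2$ on the complement $\Omega$ of the principal $A$-determinant.
\begin{enumerate}
\item[\rm(1)] The monodromy of $L$ around the $A$-discriminant is a pseudo-reflection if and only if
\[
L\simeq L_A(c)\otimes\C\prod_F\Delta_F^{s_F}
\]
for some $c\in\C^n$ and $s_F\in\C$.
\item[\rm(2)] For a given $c$, one has $L\simeq L_A(c)$ if and only if this monodromy is a pseudo-reflection, condition {\rm(\ref{crossing})} holds, and the monodromy along the orbits of $\Gm^n$ is that of $x^{-c}$.
\item[\rm(3)] Only finitely many irreducible local systems on $\Omega$ have the same local monodromies in $\PP^N$ as a given non-resonant system $M_A(c)$.
\end{enumerate}
\end{thm}

\begin{proof}
Suppose that $L=L_A(c)$. Its intersection complex corresponds to the simple module $I_A(c)$. Over $Y$, the characteristic cycle of $\FL^{-1}I_A(c)$ is the conormal bundle of $Y$, with multiplicity one. Hence $\rank(T-1)=1$. At a point of type (iv), the conormal variety of the crossing contains a covector in $Y$, so it does not occur in the cycle. This is (\ref{crossing}). The Euler operators in (\ref{GKZ}) give the monodromy along the orbits.

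The converse statements in (1) and (2) follow from Proposition \ref{prop:inverse}. For (2), note that the monodromy along the orbits determines $c$ modulo $\Z^n$.

The local systems in (3) have rank equal to the normalised volume of $A$, which is at least $5$. By (1) and Theorem \ref{thm:GKZrigid}, all of them are rigid. By Corollary \ref{cor:properties}(3), their conjugacy classes are connected components of one algebraic variety, so they are finite in number.
\end{proof}

In Case 1, condition (\ref{crossing}) is empty, and Proposition \ref{prop:inverse} reads as follows.

\begin{thm}\label{thm:projective}
Let $X$ be a smooth connected projective variety of positive dimension, embedded by a $5$-jet ample linear system $V$. Consider an irreducible representation of $\pi_1(V\setminus\nabla)$ of dimension $\ge2$ which sends a meridian to a pseudo-reflection. Then it is the generic monodromy of the Fourier transform of the minimal extension of a rank one local system on the punctured cone over $X$.
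\end{thm}

\begin{exa}
For forms of degree $k\ge5$ in $m+1\ge2$ variables, the punctured cone has fundamental group $\Z/k\Z$. So the fundamental group of the space of smooth forms has at most $k$ representations of this kind.
\end{exa}

\begin{exa}
The number $5$ in (\ref{large}) is optimal. Take $h_z=z_0+z_1x+\dots+z_4x^4$. The motion of the roots gives a surjection from $\pi_1(\Omega)$ to the braid group on four strands. This group maps onto the braid group on three strands by identifying $\sigma_1$ and $\sigma_3$. The reduced Burau representation, with a general parameter, thus gives an irreducible local system of rank two whose meridians are semisimple pseudo-reflections.

For this local system, $(\sigma_1-1)(\sigma_3-1)\ne0$. For any $L_A(c)$ this product vanishes, by the argument which gave (\ref{crossing}) in the proof of Theorem \ref{thm:Levelt}. So part (1) of that theorem fails here.
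\end{exa}

\begin{exa}
Finiteness in Theorem \ref{thm:Levelt}(3) cannot be improved to uniqueness. Let the $\ca(j)$ be the lattice points of the triangle with vertices $(5,0)$, $(0,5)$ and $(-5,-5)$. Put
\[
c_\pm=\Big(\gamma,\ \pm\frac13,\ \mp\frac13\Big),\qquad5\gamma\notin\Z.
\]
Both parameters are non-resonant. Each of the three reflections of the triangle permutes the variables $z_j$, and interchanges $c_+$ and $c_-$ modulo $\Z^3$. Each component of $\PP^N\setminus\Omega$ is stable under one of these reflections. Hence $L_A(c_+)$ and $L_A(c_-)$ have the same local monodromy around every component. They are not isomorphic, because their monodromies along the torus orbits differ.
\end{exa}

\end{document}
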